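# Size Lower Bounds for Sums-of-Squares Refutations up to the Spectral Threshold

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, for every fixed $k\ge3$ and $\epsilon>0$, a random $k$-CNF formula with $n$ variables and at most $n^{k/2-\epsilon}$ clauses has, with high probability, no Sums-of-Squares (SOS) refutation with polynomially many monomials. The lower bound is $n^{\Omega(\log\log n/\log\log\log n)}$, with no restriction on the degree or the coefficients. The exponent $k/2$ is optimal, whereas the bounds given by the size-degree trade-off stop at $(k+2)/4$. For coefficients of magnitude at most $2^{n^{\delta}}$, with $\delta>0$ small enough, we get an exponential bound. It follows that SOS has no polynomial-size counterpart of the Feige–Kim–Ofek certificates for random 3-CNF formulas. The main tool is a hitting theorem: any moderately large family of wide monomials can be annihilated by adding short equations to an expanding parity system, without creating a low-degree contradiction.

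## 1 Introduction

A random $k$-CNF formula with $n$ variables and $m$ clauses is unsatisfiable with high probability once $m/n$ exceeds a constant that depends on $k$. Known methods need many more clauses to certify this efficiently. Spectral methods succeed when $m$ exceeds $n^{k/2}$ by a polylogarithmic factor, and their certificates are Sums-of-Squares (SOS) refutations of constant degree [2, 5]. An SOS refutation of constraints $q_i\ge0$ and $p_i=0$ on Boolean variables is an identity

$$-1=\sigma_0+\sum_i \sigma_iq_i+\sum_i g_ip_i \tag{1}$$

on the Boolean cube, where the $\sigma_i$ are sums of squares and the $g_i$ are arbitrary polynomials.

The degree needed below the spectral threshold $n^{k/2}$ is well understood. Following Grigoriev [12] and Schoenebeck [19], Kothari, Mori, O'Donnell and Witmer [15] proved a lower bound of order $n/\Delta^{2/(k-2)}$ at density $\Delta=m/n$, up to a factor of $\log\Delta$. Zhu, Ren and Liu [20] recently removed this factor for parity constraints, and hence for clauses. In particular, the degree is $n^{\Omega(1)}$ when $m\le n^{k/2-\epsilon}$.

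A refutation of high degree may nevertheless be short, since it may use only a few monomials chosen to suit the formula. The general tool for excluding this is the size-degree trade-off of Atserias and Hakoniemi [4], which turns a degree lower bound $D$ into a lower bound $\exp(\Omega(D^2/n))$ on the number of monomials. It says nothing when $D\le\sqrt n$, that is, when $m\ge n^{(k+2)/4}$. For $k=3$ it leaves open the range between $n^{5/4}$ and $n^{3/2}$. Short certificates do exist inside this range: Feige, Kim and Ofek [11] found them at $O(n^{7/5})$ clauses. This raises the question of whether polynomial-size SOS refutations can also get below the spectral threshold.

In this paper we show that they cannot. For $m\le n^{k/2-\epsilon}$, with high probability every SOS refutation has $n^{\Omega(\log\log n/\log\log\log n)}$ monomials. The refutation may have any degree, arbitrary real coefficients, and separate variables for negated literals. Thus the threshold for polynomial-size SOS refutations is $n^{k/2\pm o(1)}$. The underlying theorem applies to every expanding system of parity equations, and its bound does not involve the number of variables. The bound is superpolynomial but not exponential; we obtain an exponential bound only when the coefficients are restricted.

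To our knowledge, no superpolynomial SOS size bound was known near the threshold. Lower bounds for extended formulations [9, 14, 16] concern a relaxation that is fixed before the instance is given, so they do not apply to monomials that depend on the instance. Dense random formulas have a longer history in the weaker Resolution system [6, 7], for which we claim nothing new.

The usual size lower bounds assign values to variables until all wide monomials have vanished. Our monomials may have width far below $\sqrt n$, and a dense formula does not survive the assignments needed to kill them. We proceed instead in three steps: (1) delete the wide monomials, at the price of new axioms saying that they vanish; (2) make these axioms true by adding short parity equations, which we call *checks*; and (3) build a pseudo-expectation for the enlarged system. Step (1) borrows the idea of extra axioms from Razborov's pseudo-width method [18]. Step (3) is the construction of Grigoriev and Schoenebeck. The work lies in step (2), where there are two obstacles.

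The first is that the checks may contradict each other. If many wide monomials live on a small set of variables, then giving each its own check overdetermines that set. Such monomials must share their checks. We arrange this by using only *stable* tuples of variables, meaning that a short subtuple does not occur in many more monomials than the whole tuple does. The second obstacle is that the checks may combine with the original equations into a contradiction. Expansion implies that, apart from the variables whose value is forced, every small set of variables splits into a constant number of linearly independent parts. We use this to show that such combinations are unlikely when the checks are chosen at random.

The outcome is a Hitting Theorem, which we state and apply in Section 3 and prove in Section 5. Section 4 draws the consequences for random $k$-SAT and $k$-XOR, for Positivstellensatz refutations, and for the Feige–Kim–Ofek certificates.

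## 2 Preliminaries

We write $[n]=\{1,\dots,n\}$ and use natural logarithms. We identify a variable with its index, and a finite set with its characteristic vector over $\mathbb F_2$. Thus $S+S'$ denotes symmetric difference.

### 2.1 Sums-of-Squares refutations

Polynomials have real coefficients and are written in variables $x_1,\dots,x_n$ and their twins $\bar x_1,\dots,\bar x_n$. They are evaluated at $x\in\{0,1\}^n$ with $\bar x_v=1-x_v$. Equality means equality as functions on this cube, and the degree of a function is that of its multilinear expansion. The characters $\chi_S=\prod_{v\in S}(1-2x_v)$ with $|S|\le d$ form a basis of the functions of degree at most $d$.

A monomial that contains both $x_v$ and $\bar x_v$ is zero, and we discard it. Any other monomial is a conjunction of literals, and its *width* is the number of distinct literals in it.

In a refutation (1), each $\sigma_i$ is given as a sum of squares $\sum_j f_{ij}^2$. The *explicit monomials* are those of the $f_{ij}$ and the $g_i$. Their number, counted with multiplicity, is the *monomial size*. This is the measure of [4]. It charges nothing for coefficients or for the use of the Boolean axioms.

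### 2.2 Parity systems

A *$k$-parity system* $F$ is a list of equations $\sum_{v\in C_i}x_v\equiv\beta_i \pmod 2$ with $|C_i|=k$. The set $C_i$ is the *support* of the equation. For a set $I$ of equations, put

$$\Gamma(I)=\bigcup_{i\in I}C_i,\qquad \partial I=\sum_{i\in I}C_i .$$

The system is *$(r,\eta)$-expanding* if $|\Gamma(I)|\ge(k/2+\eta)|I|$ whenever $|I|\le r$. At least $2|\Gamma(I)|-k|I|$ variables occur exactly once in $I$, so expansion implies

$$|\partial I|\ge2\eta|I|\qquad\text{for }|I|\le r. \tag{2}$$

A system $Q$ of polynomial equations and inequalities is an *$\omega$-local relaxation* of $F$ if each of its constraints has an associated set $I$ of at most $\omega$ equations with two properties. The constraint mentions only variables of $\Gamma(I)$ and their twins, and it holds at every Boolean solution of $I$.

### 2.3 Forced variables and independent sets

Let $F$ be $(r,\eta)$-expanding, and put $a=\lceil1+k/(2\eta)\rceil\ge2$. A variable $v$ is *forced* if $\partial I=\{v\}$ for some $I$ with $|I|\le r/2$. By (2) this $I$ is unique, and the sum of its equations gives $x_v$ a *forced value*. We write $Q'$ for the result of substituting all forced values into $Q$.

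A set of variables is *independent* if it contains no non-empty set $\partial I$ with $|I|\le r/2$. The next lemma combines a closure argument in the style of [1] with Edmonds' theorem [10]: if every subset $V'$ of a matroid has rank at least $|V'|/a$, then the matroid is a union of $a$ independent sets.

**Lemma 1.** *Every set $V$ of at most $\eta r/2$ unforced variables can be partitioned into $a$ independent sets, some possibly empty.*

*Proof.* If $|I|\le r/2$ and $\partial I\subseteq V$, then $|I|\le r/4$ by (2). Hence these sets $\partial I$ form a linear subspace of $\mathbb F_2^V$, and the independent subsets of $V$ form a binary matroid. Let $V'\subseteq V$, and let $U$ be a maximal independent subset of $V'$. It suffices to show that $|V'|\le a|U|$.

Let $I^*$ be a largest set of at most $r$ equations such that

$$|U\cup\Gamma(I^*)|\le|U|+k|I^*|/2. \tag{3}$$

The empty set satisfies (3), so $I^*$ exists. Expansion gives $\eta|I^*|\le|U|$. Therefore $|I^*|\le r/2$, and $W=U\cup\Gamma(I^*)$ has size at most $a|U|$. We claim that $V'\subseteq W$.

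Suppose $v\in V'\setminus W$. By maximality of $U$, there is an $I$ with $|I|\le r/2$ and $v\in\partial I\subseteq U\cup\{v\}$. Let $I'=I\setminus I^*$. A variable outside $W$ occurs as often in $I'$ as in $I$. This number is odd for $v$ and even for the others, and in particular $I'\neq\emptyset$.

Some variable of $W$ occurs in $I'$, since otherwise $\partial I'=\{v\}$ and $v$ would be forced. So $I'$ has at most $k|I'|-1$ occurrences of variables outside $W$. All of these variables except $v$ occur at least twice, whence $|\Gamma(I')\setminus W|\le k|I'|/2$. Then $I^*\cup I'$ satisfies (3) and has size at most $r$, contradicting the choice of $I^*$. ∎

## 3 Size Lower Bound

Fix $k\ge3$ and $\eta>0$. The phrase "for large $r$" and all asymptotic notation refer to $r\to\infty$, with constants that depend only on $k$ and $\eta$. Our main result is the following.

**Theorem 1.** *For large $r$, let $Q$ be an $\omega$-local relaxation of an $(r,\eta)$-expanding $k$-parity system, where $\omega\le r^{1/17}$. Then every SOS refutation of $Q$ has monomial size at least*

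$$r^{\log\log r/(60\log\log\log r)} .$$

A simpler argument shows that a refutation of subexponential size would need very large coefficients.

**Theorem 2.** *There is a $\gamma>0$ such that the following holds for large $r$. Let $Q$ be a $1$-local relaxation of an $(r,\eta)$-expanding $k$-parity system, and suppose its polynomials take values in $[-1,1]$ on the cube. If an SOS refutation of $Q$ has $s$ explicit monomials, all with coefficients of magnitude at most $c$, where $c\ge1$, then $sc\ge2^{\gamma r}$.*

### 3.1 Compatible checks

A *check* is a non-empty tuple $K$ of variables, with repetitions allowed. Let $\partial K$ be the set of its entries of odd multiplicity. For a set $\mathcal K$ of checks, let $\partial\mathcal K=\sum_{K\in\mathcal K}\partial K$. A set $\mathcal H$ of checks is *$d$-compatible* with $F$ if

$$|\partial\mathcal K+\partial I|>|\mathcal K|$$

for every $\mathcal K\subseteq\mathcal H$ with $1\le|\mathcal K|\le2d$ and every $I$ with $|I|\le r/4$.

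Theorem 1 uses the parameters

$$B=\lfloor r^{1/17}\rfloor,\quad w=B^8,\quad L=\Big\lfloor\frac{\log\log r}{3\log\log\log r}\Big\rfloor,\quad b=8aL(L+7),\quad J=b^L .$$

For large $r$, the number $B^L$ exceeds the bound in Theorem 1. Moreover $\log J=L(2\log L+O(1))\le(2/3+o(1))\log\log r$. Hence, for every constant $C$ and large $r$,

$$(CJ)^J\le B. \tag{4}$$

**Theorem 3 (Hitting Theorem).** *For large $r$, let $F$ be an $(r,\eta)$-expanding $k$-parity system with at most $B^{L+1}$ equations. Let $\mathcal T$ be a family of at most $B^L$ sets, each consisting of $w$ unforced variables. Then there is a set $\mathcal H$ of checks of length at most $J$ that is $9w$-compatible with $F$, and such that every $T\in\mathcal T$ contains all entries of some check in $\mathcal H$.*

The proof is given in Section 5.

### 3.2 Pseudo-expectations

The next lemma adapts the construction of [12, 19] to compatible checks.

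**Lemma 2.** *Let $F$ be $(r,\eta)$-expanding, and let $\mathcal H$ be a $d$-compatible set of checks of length at most $j$, where $d\ge\max\{k,j\}$ and $(j+1)d\le\eta r/4$. Attach to each $K\in\mathcal H$ an arbitrary parity equation with support $\partial K$. Call an equation* basic *if it is one of these, belongs to $F$, or states a forced value. There is a linear functional $E$ on functions of degree at most $d$, with $E(1)=1$, such that:*

1. *$E(f^2)\ge0$ whenever $\deg f\le d/2$.*
2. *$E(f)=0$ whenever $f$ vanishes on all common solutions of some basic equations whose support sizes sum to at most $d-\deg f$.*
3. *Let $Q$ be an $\omega$-local relaxation of $F$, and let $R$ be an expression like the right-hand side of (1) for $Q'$. If its explicit monomials have width at most $e$, and $2e+3k\omega\le d$, then $E(R)\ge0$.*

*Proof.* Let $\Lambda$ consist of the pairs $(\mathcal K,I)$ with $\mathcal K\subseteq\mathcal H$, $|\mathcal K|\le d$ and $|I|\le r/8$ whose *support* $\partial\mathcal K+\partial I$ has size at most $d$. Each pair represents the sum of its equations. Every basic equation is represented; for forced values this follows from (2).

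Suppose that the componentwise sum $(\mathcal K,I)$ of two pairs in $\Lambda$ has support of size at most $d$. Compatibility gives $|\mathcal K|\le d$. Then $2\eta|I|\le|\partial I|\le(j+1)d$, so $|I|\le r/8$ and the sum belongs to $\Lambda$. If its support is empty, compatibility gives $\mathcal K=\emptyset$, and (2) gives $I=\emptyset$. Thus a pair in $\Lambda$ is determined by its support.

Set $E(\chi_S)=(-1)^\beta$ if a pair in $\Lambda$ has support $S$ and right-hand side $\beta$. Set $E(\chi_S)=0$ for all other $S$ of size at most $d$. By the previous paragraph,

$$E(\chi_{S+C})=E(\chi_S)E(\chi_C)\quad\text{if }E(\chi_C)\ne0\text{ and }|S|,|S+C|\le d. \tag{5}$$

For item 1, define $S\sim S'$ by $E(\chi_{S+S'})\neq0$, on sets of size at most $d/2$. By (5) this is an equivalence relation. Let $S_0$ range over representatives of its classes. For $f=\sum_S\hat f(S)\chi_S$, equation (5) gives

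$$E(f^2)=\sum_{S_0}\Big(\sum_{S\sim S_0}\hat f(S)E(\chi_{S+S_0})\Big)^2\ge0 .$$

For item 2, (5) shows that multiplying by the indicator $(1+(-1)^\beta\chi_C)/2$ of a basic equation does not change the value of $E$, as long as the degrees sum to at most $d$. Multiplying $f$ by all the indicators in question gives zero.

For item 3, consider a constraint of $Q'$. It mentions at most $k\omega$ variables. It holds on the common solutions of its associated equations and the forced values of their variables, and these basic equations have total support size at most $2k\omega$.

If the constraint is $p=0$, item 2 gives $E(gp)=0$ for its multiplier $g$. If it is $q\ge0$, let $h$ be the function $\sqrt{\max\{q,0\}}$. Both $h$ and $q-h^2$ depend on at most $k\omega$ variables. Items 2 and 1 give $E(f^2q)=E((fh)^2)\ge0$ for each square $f^2$ in its multiplier. Finally, $E(\sigma_0)\ge0$ by item 1. ∎

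### 3.3 Removing wide monomials

An *orientation* is a choice of a literal $y_v\in\{x_v,\bar x_v\}$ for every $v$. We write $y^S=\prod_{v\in S}y_v$. Under a suitable orientation, deleting the wide monomials of a refutation leaves an error of a simple form.

**Lemma 3.** *Let $-1=R$ be an SOS refutation of monomial size $s<\exp(w/2)$. Let $R'$ result from $R$ by deleting all explicit monomials of width greater than $4w$. There are an orientation and a family $\mathcal T$ of at most $s$ sets, each consisting of $w$ variables that occur in $R$, with the following property. In the expansion $1+R'=\sum_Sc_Sy^S$, every $S$ with $c_S\ne0$ contains a member of $\mathcal T$.*

*Proof.* Choose the orientation uniformly at random. By Hoeffding's inequality, a monomial of width $u>4w$ has fewer than $w$ literals of the form $y_v$ with probability at most $\exp(-u/8)<1/s$. So there is an orientation under which every deleted monomial has a factor $y^T$ with $|T|=w$. Let $\mathcal T$ contain one such $T$ for each deleted monomial.

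Suppose that $S$ contains no member of $\mathcal T$, and let $S'\subseteq S$. At the point where $y$ is the characteristic vector of $S'$, all deleted monomials vanish. There $1+R'=1+R=0$. By Möbius inversion, $c_S$ is an alternating sum of these values, so $c_S=0$. ∎

*Proof of Theorem 1.* Suppose that $Q$ has a refutation of monomial size at most $B^L$. At most $B^L$ constraints have a non-zero multiplier. Keep only these, and keep only their associated parity equations. Since $\omega\le B$, the remaining system $F$ has at most $B^{L+1}$ equations, and it is still expanding.

Substitute the forced values of $F$. This gives a refutation $-1=R$ of $Q'$ in which only unforced variables occur. Let $y$, $\mathcal T$ and $R'$ be given by Lemma 3, and let $\mathcal H$ be given by Theorem 3. To each check $K=(v_1,\dots,v_j)$ in $\mathcal H$ attach the equation

$$y_{v_1}+\dots+y_{v_j}\equiv j+1\pmod 2. \tag{6}$$

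In terms of $x$, this is a parity equation with support $\partial K$. For large $r$, Lemma 2 applies with $d=9w$ and length bound $J$. Since $8w+3k\omega\le d$, item 3 gives $E(1+R')\ge1$.

On the other hand, $1+R'$ is a linear combination of monomials $y^S$ such that $|S|\le8w+k\omega$ and $S$ contains a member of $\mathcal T$. Such an $S$ contains all entries of some check. Equation (6) fails when these literals all equal $1$, so $y^S$ vanishes on its solutions. Since $|S|+J\le d$, item 2 gives $E(y^S)=0$. Hence $E(1+R')=0$, a contradiction. ∎

### 3.4 Bounded coefficients

When the coefficients are bounded, it is enough to give the wide monomials small values, and no checks are needed.

*Proof of Theorem 2.* Let $d=\lfloor\eta r/4\rfloor$, and let $E$ be the functional constructed in Lemma 2 for $\mathcal H=\emptyset$ and $j=0$.

Let $\mu$ be a conjunction of width $u\le d/2$ on unforced variables. By Lemma 1, it has a subconjunction $\mu_0$ on an independent set of $u_0\ge u/a$ variables. The definition of $E$ gives $E(\mu_0)=2^{-u_0}$. Both $\mu$ and $\mu_0-\mu$ equal their own squares, so

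$$0\le E(\mu)\le2^{-u/a}. \tag{7}$$

We may assume $s\le2^{\gamma r}$. Substitute the forced values. Write each constraint as a combination of at most $2^k$ conjunctions with coefficients in $[-1,1]$, and multiply out without collecting terms. This expresses $-1$ as a combination of at most $2^ks^2$ conjunctions, with coefficients of magnitude at most $c^2$.

Put $p=1/(8a)$ and $h=pd/8$. Choose a random orientation, and a random set $A$ that contains each variable independently with probability $p$. If $\gamma$ is small enough, Chernoff's bound and a union bound give a choice such that each of these conjunctions, of width $u$ say, satisfies the following:

- If $u>h/4$, it has at most $2pu$ variables in $A$.
- If $u>d/2$, it has more than $h$ literals $y_v$ with $v\in A$.

Let $\pi$ be the linear map that fixes $y^S$ if $|S\cap A|\le h$ and sends it to zero otherwise. It fixes the conjunctions of width at most $h$, and it annihilates those in our list of width greater than $d/2$. If $\mu$ is in the list and has width $h/4<u\le d/2$, then $\pi\mu$ is a signed sum of at most $2^{2pu}$ conjunctions of width between $u/2$ and $u$. By (7),

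$$|E(\pi\mu)|\le2^{2pu-u/(2a)}\le2^{-h/(16a)} .$$

Now apply $E\circ\pi$ to the refutation. The expression obtained by keeping only the explicit monomials of width at most $h/4$ is fixed by $\pi$, and it contributes a non-negative amount by Lemma 2. Every other conjunction in the list has width greater than $h/4$. Therefore $1\le2^ks^2c^2\,2^{-h/(16a)}$. Since $h=\Omega(r)$, the theorem follows. ∎

## 4 Applications

### 4.1 Random formulas

In a random $k$-SAT or $k$-XOR instance, the supports of the $m$ constraints are independent uniform $k$-subsets of $[n]$, and the signs are uniform. Our lower bounds use only the supports, through a standard estimate.

**Lemma 4.** *Let $0<\epsilon\le1$ and $m\le n^{k/2-\epsilon}$. With probability $1-o(1)$, the supports are $(r,\epsilon/2)$-expanding for $r=\lfloor n^{\epsilon/(4k)}\rfloor$.*

*Proof.* If $t\le r$ supports violate expansion, they lie in a set of $\lfloor(k+\epsilon)t/2\rfloor\le kt$ variables. The probability that this happens for some $t$ supports is at most

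$$m^t\,n^{(k+\epsilon)t/2}\,(kt/n)^{kt}\le\big(k^kn^{-\epsilon/4}\big)^t .$$

The sum over $t\ge1$ tends to zero. ∎

We encode a constraint by the equation saying that the indicator of its violation is zero. A clause follows from the parity equation stating that an odd number of its literals are true. Thus both kinds of instance are $1$-local relaxations of a parity system with the same supports, and Theorems 1 and 2 give the following.

**Corollary 1.** *For every $k\ge3$ and $\epsilon>0$ there is a $\delta>0$ such that, with probability $1-o(1)$, the following holds for a random $k$-SAT or $k$-XOR instance with $m\le n^{k/2-\epsilon}$ constraints.*

1. *Every SOS refutation has monomial size at least $n^{\delta\log\log n/\log\log\log n}$.*
2. *Every SOS refutation whose explicit monomials have coefficients of magnitude at most $2^{n^\delta}$ has monomial size at least $2^{n^\delta}$.*

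*Both statements remain true if the signs are chosen adversarially after the supports.*

Item 1 holds for every local encoding, including the encoding of clauses by linear inequalities.

Conversely, Allen, O'Donnell and Witmer [2] show that $n^{k/2}\log^{O(1)}n$ random constraints suffice, with high probability, for an SOS refutation of degree $O(k)$. By factoring the Gram matrix of its sum of squares, such a refutation can be written with $n^{O(k)}$ monomials. This determines the threshold.

**Corollary 2.** *Fix $k\ge3$ and $\alpha>1$, and let $m=\lceil n^\alpha\rceil$. With probability $1-o(1)$, a random $k$-SAT or $k$-XOR instance has an SOS refutation of polynomial monomial size if $\alpha>k/2$, and has none if $\alpha<k/2$.*

### 4.2 Other proof systems

A Positivstellensatz refutation of product-width $\omega$ may also use products of up to $\omega$ inequalities in place of the $q_i$ in (1). Adding these products to a $1$-local relaxation gives an $\omega$-local one. Hence item 1 of Corollary 1 holds for Positivstellensatz refutations of product-width $n^{\delta}$, after decreasing $\delta$ if necessary. A bound of the same form holds for the size of Polynomial Calculus refutations over the reals, since SOS simulates that system with polynomial overhead [8].

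Müller and Tzameret [17] turned the certificates of [11] into polynomial-size $\mathrm{TC}^0$-Frege refutations of random 3-CNF formulas with at least $Cn^{7/5}$ clauses, for a constant $C$. Corollary 1 rules out the same for SOS.

**Corollary 3.** *Fix $7/5<\alpha<3/2$. With probability $1-o(1)$, a random 3-CNF formula with $\lceil n^\alpha\rceil$ clauses has a polynomial-size $\mathrm{TC}^0$-Frege refutation and no polynomial-size SOS refutation.*

## 5 The Hitting Theorem

It remains to prove Theorem 3. Fix $F$ and $\mathcal T$ as in its statement, and let $d=9w$. A check has *level* $\ell\in[L]$ if its length is $b^\ell$. Whenever a level is fixed, we abbreviate

$$j=b^\ell,\qquad i=b^{\ell-1},\qquad \theta=2^{-8a}B^{-1/i}\ \ge\ 2^{-8a}/B .$$

### 5.1 Stable checks and zones

For a tuple $K$, let $N(K)$ be the number of sets in $\mathcal T$ that contain all its entries. A *subtuple* is obtained by keeping some of the positions. A check $K$ of level $\ell$ is *stable* if $N(K)\ge1$ and $N(K')\le B\cdot N(K)$ for every subtuple $K'$ of length $i$. We find stable checks by a density-increment argument, related to the passage to spread families in work on sunflowers [3].

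**Lemma 5.** *For every $T\in\mathcal T$ there is a level at which $T^j$ contains at least $w^j/B$ stable checks.*

*Proof.* Every $K\in T^J$ has a subtuple that is a stable check. Otherwise, starting from $K_L=K$, we could repeatedly pass to a subtuple $K_{\ell-1}$ of $K_\ell$ of length $b^{\ell-1}$ with $N(K_{\ell-1})>B\cdot N(K_\ell)$. This would end with $N(K_0)>B^L\ge|\mathcal T|$.

There are $2^J$ sets of positions, so one of them yields a stable check for at least a $2^{-J}$ fraction of $T^J$. If this set has size $j$, then at least the same fraction of $T^j$ is stable. Finally, $2^J\le B$ by (4). ∎

A *zone* of level $\ell$ is a union of at most $18J/\theta$ members of $\mathcal T$. Zones play the role of containers, as in the method of Kleitman and Winston [13]. There are few of them, and they capture the part of any small set that matters to $\mathcal T$.

**Lemma 6.** *At every level, each set $U$ with $|U|\le2dJ$ can be assigned a zone $Z(U)$ such that $|(T\cap U)\setminus Z(U)|\le\theta w$ for all $T\in\mathcal T$. Moreover, $Z(U)=\emptyset$ if $|U|\le\theta w$.*

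*Proof.* Start with the empty zone, and add a set $T$ that violates the inequality for as long as one exists. Each step covers more than $\theta w$ new elements of $U$. So there are at most $2dJ/(\theta w)=18J/\theta$ steps, and none if $|U|\le\theta w$. ∎

A check of level $\ell$ is *heavy on* $Z$ if at least $i$ of its positions hold variables of $Z$.

**Lemma 7.** *For every zone $Z$ of level $\ell$, at most $B^3w^j$ stable checks of that level are heavy on $Z$.*

*Proof.* There are at most $2^j|Z|^i$ ways to choose $i$ positions and fill them with a tuple $K'$ of variables from $Z$. Summing over all completions $K$ to length $j$ gives

$$\sum_KN(K)=N(K')\,w^{j-i}.$$

A stable completion has $N(K)\ge N(K')/B>0$, so there are at most $Bw^{j-i}$ stable completions. The total is at most

$$2^jB\,(|Z|/w)^i\,w^j\le2^jB^2\,(18J\cdot2^{8a})^i\,w^j\le B^3w^j ,$$

where the last step uses (4). ∎

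### 5.2 Sums of random checks

A sequence of checks of level $\ell$ is *scattered* if, for every zone of that level, fewer than $B^6$ of its terms are heavy on the zone. The next lemma bounds the chance that a scattered sequence has a prescribed sum modulo a small set of equations of $F$.

**Lemma 8.** *Fix a level, an integer $1\le u\le2d$, sets $T_1,\dots,T_u\in\mathcal T$, and a set $z$ of variables. Choose $K_t\in T_t^{\,j}$ uniformly and independently. The probability that $(K_1,\dots,K_u)$ is scattered and*

$$\partial K_1+\dots+\partial K_u+z=\partial I\quad\text{for some }|I|\le r/4 \tag{8}$$

*is at most $(a+1)B^{-ub/(4a)}$.*

*Proof.* Concatenate the checks into a sequence $v_1,\dots,v_M$ of independent random variables, where $M=uj\le2dJ$. The set $T_1\cup\dots\cup T_u$ has at most $18B^{16}\le\eta r/2$ elements. By Lemma 1, fix a partition of it into independent sets $V_1,\dots,V_a$.

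For $P\subseteq[M]$ and $c\in\{0,\dots,a\}$, we define a set $U_{P,c}$ of size at most $M$ that depends only on the values $v_t$ with $t\notin P$. Let $U_{P,0}$ be the set of these values. For $c\ge1$, let $U_{P,c}$ be the set $U\subseteq V_c$ of size at most $M$ such that

$$U+\sum_{t\notin P}\{v_t\}+z=\partial I\quad\text{for some }|I|\le r/4,$$

and let it be empty if there is no such set. There is at most one, because the sum of two would be a subset of the independent set $V_c$ of the form $\partial I$ with $|I|\le r/2$.

Consider an outcome that is scattered and satisfies (8). We first find $P$ and $c$ such that

$$|P|\ge M/(2a)\quad\text{and}\quad v_t\in U_{P,c}\text{ for all }t\in P. \tag{9}$$

If at least $M/4$ positions repeat an earlier value, let $P$ be the set of these positions and let $c=0$. Otherwise, more than $M/2$ positions hold a value that occurs exactly once. At least $M/(2a)$ of these have their value in the same class $V_c$, and we let $P$ be the set of those positions. By (8) and uniqueness, $U_{P,c}=\{v_t:t\in P\}$. So (9) holds in both cases.

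Let $Z=Z(U_{P,c})$. We claim that at most $M/(4a)$ positions hold a value in $Z$. This is clear if $Z$ is empty. Otherwise Lemma 6 gives $M>\theta w\ge2^{-8a}B^7$, and hence $B^6J\le M/(8a)$ by (4). Since the sequence is scattered, the number of positions in question is at most

$$ui+B^6j\le M/b+M/(8a)\le M/(4a).$$

Thus there is a set $P'\subseteq P$ with $|P'|\ge M/(4a)$ such that

$$v_t\in U_{P,c}\setminus Z(U_{P,c})\quad\text{for all }t\in P'. \tag{10}$$

Now fix any triple $(P,P',c)$ with $P'\subseteq P$ and $|P'|\ge M/(4a)$, and condition on the values outside $P$. This fixes the set in (10). By Lemma 6, each $v_t$ with $t\in P'$ falls in that set with probability at most $\theta$, independently of the others. So (10) has probability at most

$$\theta^{M/(4a)}=4^{-M}B^{-ub/(4a)} .$$

There are at most $(a+1)4^M$ triples, and the union bound completes the proof. ∎

### 5.3 Choosing the checks

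*Proof of Theorem 3.* Give each stable check of length $j$ the *weight* $B^2/w^j\le1$. Include each stable check in $\mathcal H$ independently, with probability equal to its weight. There are at most $B^Lw^j$ stable checks of length $j$, so the total weight is at most $LB^{L+2}\le B^{L+3}$. We show that three events each hold with probability $1-o(1)$.

*Every $T\in\mathcal T$ contains a chosen check.* By Lemma 5, this fails with probability at most $B^L\exp(-B)=o(1)$.

*At every level, the chosen checks form a scattered sequence.* Fix a level and a zone of that level. By Lemma 7, the expected number of chosen checks of this level that are heavy on the zone is at most $B^5$. The probability that there are $B^6$ or more is at most

$$\frac{(B^5)^{B^6}}{(B^6)!}\le\exp(-B^6).$$

Since $18J/\theta\le B^2$, there are at most $L(B^L+1)^{B^2}\le\exp(B^3)$ choices of level and zone. A union bound applies.

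*No obstruction has all its checks chosen.* Let $X$ be the set of variables that occur in $F$ or in $\mathcal T$. Then $|X|+1\le kB^{L+1}+B^{L+8}+1\le B^{L+9}$. An *obstruction* consists of integers $t,u$ with $1\le t\le2d$ and $t/L\le u\le t$, a level $\ell$, a set $S\subseteq X$ with $|S|\le t$, and distinct stable checks $K_1,\dots,K_t$, such that:

- $(K_1,\dots,K_u)$ is a scattered sequence of level $\ell$;
- $\partial K_1+\dots+\partial K_t+S=\partial I$ for some $|I|\le r/4$.

The probability that all its checks are chosen is the product of their weights. We sum these products for fixed $t$, $u$ and $\ell$.

There are at most $B^{(L+9)t}$ choices for $S$, and the choices for $K_{u+1},\dots,K_t$ have total weight at most $B^{(L+3)(t-u)}$. Fix these, and put $z=S+\partial K_{u+1}+\dots+\partial K_t$. Every admissible $(K_1,\dots,K_u)$ belongs to one of at most $B^{Lu}$ products $T_1^j\times\dots\times T_u^j$. Its weight is $B^{2u}$ times its probability under the uniform distribution on that product. By Lemma 8, the admissible sequences therefore have total weight at most

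$$B^{(L+2)u}\,(a+1)\,B^{-ub/(4a)} .$$

Since $ub/(4a)\ge tb/(4aL)=(2L+14)t$, the sum for fixed $t,u,\ell$ is at most

$$(a+1)\,B^{(L+9)t+(L+3)t-(2L+14)t}=(a+1)B^{-2t}.$$

So the probability that some obstruction has all its checks chosen is at most $\sum_{t\ge1}Lt(a+1)B^{-2t}=o(1)$.

Fix an $\mathcal H$ for which all three events hold, and suppose it is not $d$-compatible. Then there are $\mathcal K\subseteq\mathcal H$ of size $1\le t\le2d$ and $I$ of size at most $r/4$ such that $S=\partial\mathcal K+\partial I$ has size at most $t$. Clearly $S\subseteq X$. Some level contains $u\ge t/L$ members of $\mathcal K$, and these form a scattered sequence by the second event. Listing them first gives an obstruction with all its checks in $\mathcal H$, contrary to the third event. Hence $\mathcal H$ is $d$-compatible, and the first event gives the remaining assertion. ∎

## 6 Concluding Remarks

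We have located the density at which random $k$-CNF formulas acquire polynomial-size SOS refutations. The main question left open is the true size below that density. We expect the exponential bound of Theorem 2 to hold for arbitrary coefficients, but our proof does not give this. To handle $B^L$ monomials, Lemma 5 needs $L$ levels, so the checks reach length $b^L$. Lemmas 5 and 7 then lose factors exponential in this length, and these factors must stay below $B$. This is what limits $L$ to order $\log\log r/\log\log\log r$.

A second question concerns other predicates. The degree lower bounds of [15] hold for every predicate that supports a pairwise uniform distribution, while our proof uses linear algebra over $\mathbb F_2$ in Lemmas 1, 2 and 8. Is the threshold exponent for polynomial size equal to the one for constant degree for every predicate?
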